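\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\xo}{x_{\mathrm{own}}}
\newcommand{\xl}{x_{\mathrm{low}}}
\newcommand{\algbox}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\linewidth}#1\end{minipage}}\par\medskip}

\title{Weighted Flow Time -- Randomization Helps Exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For weighted flow time on a single machine, Azar and Touitou gave a deterministic online algorithm which is $O(\min\{\log W,\log P,\log D\})$-competitive, where $W$, $P$ and $D$ are the maximum-to-minimum ratios of the weights, sizes and densities of the jobs. For randomized algorithms, Lindermayr recently proved a lower bound of $\Omega(\kappa)$, where
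\[
\kappa=\min\{\log\log W,\ \log\log\log P,\ \log\log\log D\}.
\]
The gap between these bounds is exponential in terms of $W$, and doubly exponential in terms of $P$ and $D$.

We give a randomized $O(\kappa\log\kappa)$-competitive algorithm, which needs no knowledge of the parameters. This determines the randomized competitive ratio up to a factor of $O(\log\kappa)$. Together with the lower bound of Bansal and Chan, it also separates randomized from deterministic algorithms exponentially. The algorithm builds on the exponential buying rule that Azar, Chiplunkar, Kutten and Touitou designed for set cover with delay.
\end{abstract}

\section{Introduction}

In the weighted flow time problem, jobs arrive over time at a single machine which allows preemption. Each job has a size and a weight, both revealed on arrival. As long as a job is alive (released but not completed), it incurs cost at a rate equal to its weight. The algorithm decides which job to run at every moment, so as to minimize the total cost.

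When all weights are equal, it is optimal to run the job of shortest remaining size. For general weights, competitive ratios are stated in terms of three parameters. These are the ratios $W$, $P$ and $D$ between the largest and the smallest weight, size and density (weight divided by size), respectively.

Chekuri, Khanna and Zhu \cite{CKZ} gave an $O(\log^2P)$-competitive algorithm for known $P$, and Bansal and Dhamdhere \cite{BD} gave an $O(\log W)$-competitive algorithm. Azar and Touitou \cite{AT} then obtained $O(\min\{\log W,\log P,\log D\})$. All of these algorithms are deterministic. Bansal and Chan \cite{BC} showed that every deterministic algorithm has competitive ratio
\[
\Omega\left(\min\left\{\sqrt{\frac{\log W}{\log\log W}},\ \sqrt{\frac{\log\log P}{\log\log\log P}}\right\}\right).
\]

Much less is known about randomized algorithms. Only recently, Lindermayr \cite{L} ruled out a constant ratio against an oblivious adversary, with a lower bound of
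\[
\Omega\bigl(\min\{\log\log W,\ \log\log\log\min\{P,D,n\}\}\bigr)
\]
for instances of $n$ jobs. This is exponentially smaller than the deterministic lower bound. Yet, to our knowledge, no randomized algorithm was known to improve asymptotically on the deterministic ones. It was thus open whether randomization helps, and where in this wide range the randomized ratio lies. We show that it lies at the lower end.

\subsection{Our Results}

Let $\kappa=\min\{\log\log W,\log\log\log P,\log\log\log D\}$. Logarithms are to base $2$, and in asymptotic expressions each logarithm is taken to be at least $2$. We obtain the following algorithms, both against an oblivious adversary.
\begin{enumerate}
\item A randomized $O(\log\log W\cdot\log\log\log W)$-competitive algorithm for known $W$.
\item A randomized $O(\kappa\log\kappa)$-competitive algorithm which knows none of $W$, $P$ and $D$. It extends the first algorithm.
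\end{enumerate}
By \cite{L}, the optimal randomized ratio as a function of $W$, $P$ and $D$ is therefore $\kappa^{1+o(1)}$. Our guarantees are local: they bound the expected alive weight of the algorithm by that of the optimum at every fixed time.

\begin{rem}
A factor of $O(\log\kappa)$ remains between our bound and that of \cite{L}, and we do not know whether it is needed. We do not settle the dependence on $n$. We also make no attempt to optimize the running time, which is polynomial in $n$ and $W$ rather than in $n$ and $\log W$.
\end{rem}

\subsection{Our Techniques}

The difficulty is visible with two weights. Suppose light jobs of total weight $w$ are alive when a huge job of weight $w$ arrives. If the algorithm runs the huge job, it holds all the jobs, while the optimum can hold the huge job alone. Suppose instead that it first completes some light jobs, and keeps a fraction $u$ of their weight. Then an optimum that keeps slightly more of them completes the huge job first. In both cases, an adversary who knows the choice makes the algorithm hold an extra weight of about $w$. Such losses can add up over the weight classes.

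We choose $u$ at random, using \textbf{the buying rule of Azar, Chiplunkar, Kutten and Touitou} \cite{ACKT} for set cover with delay. There, each element belongs to at most $K$ sets. Once the relevant delay has reached a fraction $u$ of the price of a set, a request asks to have bought a fraction
\begin{equation}\label{eq:X}
X(u)=\frac{(1+K)^u-1}{K}
\end{equation}
of that set. We borrow two features of this rule.
\begin{itemize}
\item The growth of $X$ is proportional to $X+\frac1K$, and so can be charged to these two terms. We use $X$ as the distribution function of $u$. The risk of being caught at $u$ is then paid for by the light jobs already completed in outcomes with smaller $u$. Only a loss of $\frac1K$ per weight class remains, which is harmless for $K$ classes.
\item The demands of different requests are combined by their maximum, not their sum. Correspondingly, all jobs of one weight share a single random choice. Independent choices would incur the $\frac1K$ term once per job.
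\end{itemize}

The main obstacle is that scheduling has no fixed set system. Later arrivals change which light jobs a heavy job can stand in for, and processing cannot be undone. We handle this with \textbf{a table of plans for all outcomes of the random choice}. The table satisfies one linear inequality between consecutive outcomes, which is all that the charging argument needs. This inequality survives arbitrary arrivals, provided that distinct weights differ by a factor of $\Omega(\log K)$.

For \textbf{general weights}, we split the jobs into $O(\log\log K)$ groups with such separated weights. This is the source of the factor $\log\kappa$. We balance the groups as Bansal and Dhamdhere \cite{BD} and Azar and Touitou \cite{AT} balance their bins, and our comparison with the optimum (Lemma~\ref{lem:track}) is their argument in abstract form.

For \textbf{the bounds in terms of $P$ and $D$}, we divert some jobs to a deterministic pool which is ordered by density. Outside the pool, only polylogarithmically many jobs of each weight are then alive. Hence only $O(\log\log\min\{P,D\})$ weight classes matter at any one time. The pool uses the familiar device of rounding weights and densities so that each class has a single partially processed job \cite{CKZ,AT}.

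\subsection{Other Related Work}

Exponential functions such as \eqref{eq:X} go back to work on online set cover \cite{AAABN}. The two-weight example above resembles the parking permit problem of Meyerson \cite{M}, where randomization reduces the ratio for $K$ permit types from $\Theta(K)$ to $\Theta(\log K)$.

With speed $1+\varepsilon$, running the densest job is constant-competitive for weighted flow time \cite{BLMP}. Without extra speed, polynomial lower bounds hold on two or more machines, even for randomized algorithms \cite{CKZ}. For the offline problem on one machine, an $O(\log\log P)$-approximation \cite{BP} was followed by a constant approximation in pseudo-polynomial time \cite{BGK}, and eventually by a PTAS \cite{ARW}.

\subsection*{Paper Organization}

Section~\ref{sec:pre} defines the curves through which we compare to the optimum. Section~\ref{sec:tower} gives the algorithm for separated weights, which is the core of the paper. Section~\ref{sec:general} gives the two algorithms for general weights. The second of them is analyzed in Appendix~\ref{app}.

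\section{Preliminaries}\label{sec:pre}

An instance is a finite set of jobs, where job $j$ has size $p_j>0$ and weight $w_j>0$. Jobs released at the same time are handled one by one. We round all weights up to powers of $2$, which loses a factor of $2$. From now on, weights are the rounded ones, while $W$, $P$ and $D$ refer to the original instance.

Let $\ALG(t)$ and $\OPT(t)$ be the total alive weight at time $t$ in the algorithm and in a fixed optimal schedule. The costs of the two schedules are the integrals of these functions. It therefore suffices to bound $\E[\ALG(t)]$ by a multiple of $\OPT(t)$ for every $t$. The optimal schedule never idles while it has an alive job. The \emph{volume} of a set of jobs is their total remaining size.

\begin{defn}
A \emph{curve} for a set of jobs of volume $V$ is a nondecreasing, right-continuous function $B:[0,\infty)\to[0,V]$ with $B(0)=0$ and $B(x)=V$ for all large $x$. Its \emph{height} is the least $x$ with $B(x)=V$. While jobs of the set are processed, the curve is \emph{truncated}: $B$ is replaced by $\min\{B,V\}$ for the current $V$.

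Suppose that the release of job $j$ changes $B$ to $B'$. We say that $B$ \emph{absorbs $j$ with length $\ell$} if
\[
B'(x)\ge B(x)\quad\text{and}\quad B'(x+\ell)\ge B(x)+p_j\qquad\text{for all }x\ge0.
\]
\end{defn}

Truncation never raises the height, and it does not change $B(x)$ as long as the height stays above $x$.

\begin{lem}[after \cite{BD,AT}]\label{lem:track}
Suppose that an algorithm partitions the jobs into \emph{lanes}, keeps a curve for each lane, and always works on a lane of maximum height when some job is alive. Suppose also that the sum of the curves absorbs every job $j$ with length $4w_j$. Then at every time $t$, all heights are at most $4\OPT(t)$.
\end{lem}

\begin{proof}
Let $J$ be the set of jobs alive in the optimum at time $t$. For $\tau\le t$, consider the jobs of $J$ released by time $\tau$. Let $x_\tau$ be four times their weight, and let $V_\tau$ be their volume in the optimum. Let $\Sigma_\tau$ be the sum of the curves. We claim that $\Sigma_\tau(x_\tau)\ge V_\tau$.

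This holds initially, and absorption preserves it at every release. Between releases, $x_\tau$ is constant and $V_\tau$ does not increase. While the maximum height exceeds $x_\tau$, the lane being processed has height above $x_\tau$, and so $\Sigma_\tau(x_\tau)$ is constant. Once the maximum height is at most $x_\tau$, the value $\Sigma_\tau(x_\tau)$ is the whole volume of the algorithm. Since neither schedule idles, this is also the whole volume of the optimum, which is at least $V_\tau$.

At time $t$, the claim says that $\Sigma_t(x_t)$ is the whole volume. Thus every height is at most $x_t=4\OPT(t)$.
\end{proof}

\section{The Algorithm for Separated Weights}\label{sec:tower}

Fix a power of two $c\ge4$, and let $K=2^c-1$. We describe a lane, called a \emph{tower}, for jobs whose weights belong to a geometric progression $\{b\cdot(4c)^s: s\in\mathbb Z\}$. The tower is given the machine at certain times, and must decide which of its jobs to run.

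\textbf{Description of the algorithm.} The tower has a \emph{level} for each weight $w$ in the progression. Jobs of weight $w$ are the \emph{own} jobs of this level, and jobs of smaller weight are its \emph{lighter} jobs. The level ignores heavier jobs. Let $g=w/c$. The level keeps the following data.
\begin{itemize}
\item A curve $B$ for its own and lighter jobs together. We denote its height by $H_w$.
\item A \emph{table} of $c$ rows. Row $i$ has an entry $(n_i(x),z_i(x))$ for each position $x\ge0$.
\item A random row $\xi\in\{1,\dots,c\}$, drawn once, independently of the other levels, with
\[
\Pr(\xi\le i)=X(i/c)=\frac{2^i-1}{K}.
\]
\end{itemize}
The functions $B$, $n_i$ and $z_i$ are initially zero, and are always right-continuous step functions with finitely many steps. We write
\[
n(x)=n_\xi(x),\qquad h(x)=z_\xi(x)+\frac g2\,n_\xi(x).
\]
Let $N_w$ be the number of alive own jobs. Let $A$ be the curve of the next lower level, and let $H_w^-$ be the height of $A$. The level acts as follows.

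\algbox{
\textbf{Upon the release of an own or lighter job $j$:}
\begin{enumerate}
\item Choose a length $\ell$, a set $S$ of positions, and an increment $\delta_i$ for each row $i$.
\begin{enumerate}
\item If $j$ is lighter: $\ell=2w_j$, $S=\{x\ge\ell: B(x-\ell)+p_j>B(x)\}$, and $\delta_i=(0,\ell)$.
\item If $j$ is own: $\ell=w$, $S=[a,\infty)$, and $\delta_i=(1,ig)$. Here $a\ge w$ is the least number such that $B(x-w)+p_j\ge B(x)$ for all $x\ge a$.
\end{enumerate}
\item \emph{Shift.} Simultaneously for all $x\in S$, set $B(x)$ to $B(x-\ell)+p_j$, and set the entry of each row $i$ at $x$ to its entry at $x-\ell$ plus $\delta_i$.
\item \emph{Clean up.} Simultaneously for all $i$ and $x$, set the entry of row $i$ at $x$ to its entry at the leftmost position that minimizes $z_i$ on $[x,\infty)$.
\end{enumerate}
\textbf{While the level has the machine:}
\begin{enumerate}
\item Let $\xo$ be the least position such that $n(x)\ge N_w$ for all $x\ge\xo$. Let $\xl$ be the least position such that $h(x)\ge H_w^-$ for all $x\ge\xl$.
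\item If $\xo\ge\xl$, run an own job of smallest remaining size. Otherwise, pass the machine to the next lower level. In both cases $B$ is truncated.
\end{enumerate}
}

The levels above the heaviest weight seen so far have no own jobs and pass the machine down, so they all have the same curve and table. The levels below the lightest weight are empty. Thus only finitely many levels have to be stored. We call the common curve $T$ of the top levels the \emph{curve of the tower}. Its update rule at a release is
\begin{equation}\label{eq:T}
T(x)\leftarrow\max\{T(x),\ T(x-2w_j)+p_j\}\qquad(x\ge 2w_j).
\end{equation}

For intuition, think of a position $x$ as a possible optimum which holds weight about $x$, and of $B(x)$ as a bound on the volume it can hold. The entry of row $i$ is a plan for matching this volume when $\xi=i$. The plan keeps the $n_i(x)$ largest own jobs, and keeps the lower level filled up to height $z_i(x)$, plus a margin of $g/2$ for each own job. A new own job is planned together with additional lighter jobs of height $ig$, so $i/c$ is the fraction $u$ of the introduction. The level then runs whatever the plans need last.

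The guarantee of a tower is the following.

\begin{thm}\label{thm:tower}
Suppose that the jobs given to a tower, and the times at which it has the machine, do not depend on its random choices. Let $H$ be its height at time $t$, and let $\theta\ge0$. If at most $K$ levels of weight in $(\theta,cH]$ have ever had an own job, then the expected total weight of its alive jobs heavier than $\theta$ is at most $2ecH$.
\end{thm}

Until the proof of the theorem, we fix a level of weight $w$. Primes denote values after a release. For a position $x$, let $x^\circ=x-\ell$ if $x\in S$, and $x^\circ=x$ otherwise. Thus $B'(x)=B(x^\circ)+p_j\mathbf 1_{x\in S}$. Since weights are separated by a factor of $4c$, a lighter job has
\begin{equation}\label{eq:sep}
\ell=2w_j\le g/2.
\end{equation}

\subsection{Properties of the Curve and the Table}

An own job shifts only a suffix of the positions. This suffices for absorbing it, because the curve is almost concave at scale $w$.

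\begin{lem}\label{lem:curve}
The curve $B$ absorbs every own or lighter job $j$ with length $2w_j$. Moreover, at all times,
\begin{equation}\label{eq:concave}
B(x+2w)-B(x)\ \ge\ B(y+w)-B(y)\qquad\text{for all }0\le x\le y.
\end{equation}
\end{lem}

\begin{proof}
The zero function satisfies \eqref{eq:concave}. We consider each kind of change to $B$.

\emph{Truncation at $V$.} Write \eqref{eq:concave} as $B(x+2w)+B(y)\ge B(x)+B(y+w)$. If a term on the left is truncated to $V$, then it is at least the new $B(y+w)$, and the other term is at least the new $B(x)$. Otherwise, the left side is unchanged and the right side does not increase.

\emph{Lighter job.} Here $B'(u)=\max\{B(u),B(u-\ell)+p_j\}$ for $u\ge\ell$. So $B'$ is a curve, and $j$ is absorbed. If $y\le x+w$, then \eqref{eq:concave} follows from the monotonicity of $B'$. Otherwise, let $v=(y+w)^\circ-w$. Since $\ell\le w$, we have $x^\circ\le x\le v$. We also have
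\[
B'(x+2w)\ge B(x^\circ+2w)+p_j\mathbf 1_{x\in S},\qquad B'(y)\ge B(v)+p_j\mathbf 1_{y+w\in S}.
\]
Therefore
\[
B'(x+2w)-B'(x)\ge B(x^\circ+2w)-B(x^\circ)\ge B(v+w)-B(v)\ge B'(y+w)-B'(y).
\]

\emph{Own job.} The choice of $a$ gives $B'\ge B$, and it follows that $B'$ is a curve. If $x+2w\ge a$, then $B'(x+2w)=B(x+w)+p_j\ge B(x)+p_j$. If $x+2w<a$, then the minimality of $a$ gives some $u\ge x+2w$ with $B(u)-B(u-w)>p_j$. By \eqref{eq:concave}, we get $B(x+2w)-B(x)>p_j$. Hence $j$ is absorbed with length $2w$.

It remains to check \eqref{eq:concave} for $B'$. If $x\ge a$, it is the old inequality for $x-w$ and $y-w$. Let $x<a$. Then the left side has not decreased, and by absorption it is at least $p_j$. If $y+w<a$, the right side is unchanged. Otherwise, it equals $B(y)+p_j-B'(y)\le p_j$.
\end{proof}

The next lemma says that each own job planned in row $i$ is matched by a saving of $g$ in row $i-1$. We set $z_0\equiv0$.

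\begin{lem}\label{lem:table}
After each release is handled, every $z_i$ is nondecreasing in $x$, and for all $x\ge0$,
\begin{equation}\label{eq:table}
z_c(x)\le x\qquad\text{and}\qquad z_i(x)-z_{i-1}(x)\ge g\cdot n_i(x)\quad(1\le i\le c).
\end{equation}
\end{lem}

\begin{proof}
The inequalities hold for the zero table. The shift adds $\ell$ both to the position and to $z_c$, since $cg=w$. For a lighter job, it leaves $n_i$ unchanged and decreases no difference $z_i-z_{i-1}$. For an own job, it adds $1$ to $n_i$ and $g$ to each difference. So \eqref{eq:table} holds for the table $(\tilde n_i,\tilde z_i)$ obtained by the shift.

The clean-up sets $z_i'(x)=\min_{u\ge x}\tilde z_i(u)$. This function is nondecreasing and is at most $\tilde z_i(x)$. If row $i$ at $x$ takes its entry from $u\ge x$, then
\[
z'_{i-1}(x)\le\tilde z_{i-1}(u)\le\tilde z_i(u)-g\,\tilde n_i(u)=z_i'(x)-g\,n_i'(x).\qedhere
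\]
\end{proof}

In particular, $g\,n_i(x)\le z_i(x)\le x$ for all $i$ and $x$.

\subsection{The Plans Cover the Volume}

Let $R(m)$ be the total remaining size of the $m$ alive own jobs of largest remaining size, or of all of them if $m>N_w$. We need every plan to cover the volume at its position. We prove a stronger statement, which mixes the plans of two positions. This is what allows one processing order to respect all the plans.

\begin{lem}\label{lem:cover}
At all times, and for all positions $x$ and $y$,
\begin{equation}\label{eq:cover}
R(n(x))+A(h(y))\ \ge\ \min\{B(x),B(y)\}.
\end{equation}
\end{lem}

Before the proof, we note a consequence. For $x=y\ge H_w$, the right side of \eqref{eq:cover} is the whole volume of the own and lighter jobs. Hence
\begin{equation}\label{eq:top}
N_w\le n(x)\quad\text{and}\quad H_w^-\le h(x)\qquad\text{for all }x\ge H_w.
\end{equation}
So $\xo$ and $\xl$ exist whenever \eqref{eq:cover} holds. Also $n(0)=h(0)=0$ by Lemma~\ref{lem:table}. Thus $\xo>0$ exactly when an own job is alive, and $\xl>0$ exactly when a lighter job is alive. A nonempty level therefore never chooses an empty option.

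\begin{proof}[Proof of Lemma~\ref{lem:cover}]
The inequality holds initially. We show that processing and releases preserve it.

\emph{Processing.} Let $\bar n(x)=\min_{u\ge x}n(u)$ and $\bar h(x)=\min_{u\ge x}h(u)$. Since $R$, $A$ and $B$ are nondecreasing, \eqref{eq:cover} is equivalent to
\[
R(\bar n(x))+A(\bar h(x))\ge B(x)\qquad\text{for all }x.
\]
Consider the level having the machine, until the next release or the next change of $N_w$ or $H_w^-$. For $x\ge\max\{\xo,\xl\}$, the left side is the whole volume, and the inequality holds. Let $x<\max\{\xo,\xl\}$. If $\xo\ge\xl$, then $\bar n(x)<N_w$, so running the smallest own job does not change the left side. If $\xo<\xl$, then $\bar h(x)<H_w^-$, so truncating $A$ does not change the left side. The right side does not increase.

\emph{Releases.} Let $\tilde n$, $\tilde z$ and $\tilde h$ refer to row $\xi$ after the shift and before the clean-up. Call a position $x$ \emph{minimal} if $\tilde z(x)\le\tilde z(u)$ for all $u\ge x$. The clean-up gives each position the entry of a minimal position that is at least as large. As $B'$ is nondecreasing, it suffices to prove for minimal $x$ and $y$ that
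\[
\Gamma:=R'(\tilde n(x))+A'(\tilde h(y))\ \ge\ \min\{B'(x),B'(y)\}.
\]
We always have $R'\ge R$, $A'\ge A$, $\tilde n(x)\ge n(x^\circ)$ and $\tilde h(y)\ge h(y^\circ)$. This settles the case $x,y\notin S$. We are also done whenever
\begin{equation}\label{eq:gain}
\Gamma\ge R(n(x^\circ))+A(h(y^\circ))+p_j,
\end{equation}
because the right side is at least $\min\{B(x^\circ),B(y^\circ)\}+p_j$.

\emph{Lighter job.} By Lemma~\ref{lem:curve} for the next lower level, $A$ absorbs $j$ with length $\ell$. If $y\in S$, then $\tilde h(y)=h(y^\circ)+\ell$, which gives \eqref{eq:gain}. So let $x\in S$ and $y\notin S$, in which case $\Gamma=R(n(x^\circ))+A'(h(y))$.
\begin{itemize}
\item If $y\le x^\circ$, then \eqref{eq:cover} for $(x^\circ,y)$ gives $\Gamma\ge B(y)=B'(y)$.
\item If $n(y)\le n(x^\circ)$, then \eqref{eq:cover} for $(y,y)$ gives $\Gamma\ge B(y)=B'(y)$.
\item Otherwise, $y>x^\circ$ and $n(y)\ge n(x^\circ)+1$. The monotonicity of $z_\xi$ and \eqref{eq:sep} give $h(y)\ge h(x^\circ)+g/2\ge h(x^\circ)+\ell$. Hence
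\[
\Gamma\ge R(n(x^\circ))+A(h(x^\circ))+p_j\ge B(x^\circ)+p_j=B'(x).
\]
\end{itemize}

\emph{Own job.} Now $A'=A$, and $R'(m+1)\ge R(m)+p_j$ for every $m$. If $x\in S$, then $\tilde n(x)=n(x^\circ)+1$, which gives \eqref{eq:gain}. So let $x\notin S$ and $y\in S$, in which case $\Gamma=R'(n(x))+A(\tilde h(y))$. Since $S=[a,\infty)$, we have $x<y$. As $x$ is minimal, $z_\xi(x)=\tilde z(x)\le\tilde z(y)$.
\begin{itemize}
\item If $n(x)\ge\tilde n(y)=n(y^\circ)+1$, then $\Gamma\ge R(n(y^\circ))+p_j+A(h(y^\circ))\ge B(y^\circ)+p_j=B'(y)$.
\item If $n(x)<\tilde n(y)$, then $h(x)\le\tilde h(y)$, and \eqref{eq:cover} for $(x,x)$ gives $\Gamma\ge B(x)=B'(x)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Charging Weight to Height}

We now charge the own jobs of a level to the drop in height from that level to the next. This is the only place where the distribution of $\xi$ is used.

\begin{lem}\label{lem:level}
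Under the independence assumption of Theorem~\ref{thm:tower}, the following hold at every time.
\begin{enumerate}
\item[(a)] $\E\bigl[H_w^-+\frac{w}{2c}N_w\bigr]\le\bigl(1+\frac1K\bigr)\E[H_w]$.
\item[(b)] $N_w\le cH_w/w$ and $H_w^-\le\frac32H_w$.
\item[(c)] If $H_w<w/c$, or if the level has never had an own job, then $N_w=0$ and $H_w^-\le H_w$.
\end{enumerate}
\end{lem}

\begin{proof}
All table entries in this proof are taken at position $H_w$. By \eqref{eq:top}, we have $N_w\le n_\xi$ and $H_w^-\le z_\xi+\frac g2n_\xi$. Together with $g\,n_\xi\le z_\xi\le H_w$, this gives (b). Under either assumption of (c) we have $n_\xi=0$, which gives (c).

For (a), condition on the random rows of all higher levels. The curve and the table of a level depend only on the releases and on the times at which it has the machine. Whether the level passes the machine down depends only on its table, its random row, its own jobs, and the height of the next curve. That curve, in turn, depends only on the releases and on the time passed down so far. By induction from the top, the conditioning thus fixes $H_w$ and the whole table of level $w$, while $\xi$ keeps its distribution.

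Since $\Pr(\xi=i)=2^{i-1}/K$, we have
\[
\Pr(\xi=i)=\frac1K+\Pr(\xi<i),\qquad\text{that is,}\qquad \Pr(\xi\ge i)+\Pr(\xi=i)=1+\frac1K.
\]
Let $\Delta_i=z_i-z_{i-1}$. By Lemma~\ref{lem:table}, $H_w^-+\frac g2N_w\le z_\xi+g\,n_\xi\le z_\xi+\Delta_\xi$. The conditional expectation of the last expression is
\[
\sum_{i=1}^c\Delta_i\bigl(\Pr(\xi\ge i)+\Pr(\xi=i)\bigr)=\Bigl(1+\frac1K\Bigr)z_c\le\Bigl(1+\frac1K\Bigr)H_w.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
For each level $w$, let
\[
Y_w=H_w+\frac1{2c}\sum_{v>w}v\,N_v,
\]
where $v$ ranges over levels. A level above all the weights has $Y_w=H$, which is not random. We descend one level at a time. By Lemma~\ref{lem:level}(c) and induction, every level $w>cH$ has $H_w\le H$ and $N_w=0$, so passing it does not increase $Y$. Neither does passing a level that has never had an own job. At most $K$ other levels are heavier than $\theta$. By Lemma~\ref{lem:level}(a), each of them multiplies $\E[Y]$ by at most $1+\frac1K$. Hence
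\[
\E\Bigl[\sum_{v>\theta}v\,N_v\Bigr]\le2c\Bigl(1+\frac1K\Bigr)^KH\le2ecH.\qedhere
\]
\end{proof}

\section{Randomized Algorithm for General Weights}\label{sec:general}

The powers of $2$ split into $\log(4c)$ geometric progressions of ratio $4c$. We keep one tower for each progression, and call these the \emph{$c$-towers}. Every job fits exactly one $c$-tower. We first use the towers directly, and then add the pool.

\subsection*{$O(\log\log W\cdot\log\log\log W)$-Competitive Algorithm}

Suppose that $W$ is known. There are at most $\log W+2$ distinct weights. Let $c\ge4$ be the least power of two for which $2^c-1\ge\log W+2$. Send every job to its $c$-tower, and always give the machine to a tower of maximum height, breaking ties in a fixed order.

\begin{thm}\label{thm:W}
This algorithm is $O(\log\log W\cdot\log\log\log W)$-competitive.
\end{thm}

\begin{proof}
The curve of a tower changes only by \eqref{eq:T} and by truncation. So the heights of the towers, and the division of time between them, are not random. By \eqref{eq:T}, the sum of their curves absorbs each job $j$ with length $2w_j$. Lemma~\ref{lem:track} thus bounds every height by $4\OPT(t)$. Applying Theorem~\ref{thm:tower} with $\theta=0$ to each tower gives
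\[
\E[\ALG(t)]\le 8ec\log(4c)\cdot\OPT(t),
\]
and $c=O(\log\log W)$.
\end{proof}

\subsection*{Improved $O(\kappa\log\kappa)$-Competitive Algorithm}

The \emph{size class} of job $j$ is $\lceil\log p_j\rceil$. For $c\in\{4,8,16,\dots\}$, let $K_c=2^c-1$ and $\Lambda_c=2^{K_c-3}$. Consider two conditions on the jobs released so far:
\begin{itemize}
\item[$(\mathrm W_c)$] They have at most $K_c$ distinct weights.
\item[$(\mathrm P_c)$] For each weight, the jobs of that weight have at most $\Lambda_c$ distinct size classes.
\end{itemize}
The \emph{phase} of a job is the least $c$ for which one of the conditions holds just after its release. The lanes of the algorithm are the $c$-towers for all $c$, and one additional lane, the \emph{pool}.

\textbf{The pool.} A pooled job $j$ of phase $c$ has \emph{start} $\Lambda_cw_j$ and \emph{slope} $\sigma_j=2^{\lceil\log p_j\rceil}/w_j$. Its \emph{extent} is its remaining size divided by $\sigma_j$, which is initially in $(w_j/2,w_j]$. We lay out the alive pooled jobs on $[0,\infty)$ by sweeping upward from $0$. A job is available from its start until it has been assigned its full extent. Each point is assigned to an available job of highest slope, if there is one, with ties going to the job released last. The curve $Q(x)$ of the pool is the integral over $[0,x]$ of the slope of the assigned job, where unassigned points count as $0$.

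When the pool has the machine, it runs the job at the top of the layout. This removes points from the top and changes nothing below them, so $Q$ is indeed truncated.

\algbox{
\begin{enumerate}
\item Upon the release of job $j$, let $c$ be its phase, and let $T$ be the curve of its $c$-tower.
\begin{enumerate}
\item If $(\mathrm P_c)$ holds, and $T(x+4w_j)\ge T(x)+p_j$ for all $x\le\Lambda_cw_j$, send $j$ to the pool.
\item Otherwise, send $j$ to its $c$-tower.
\end{enumerate}
\item At any time, give the machine to a lane of maximum height. Break ties in a fixed order in which the pool is last.
\end{enumerate}
}

The pool treats its jobs as divisible, and so it undercounts the weight of those that are nearly complete. Their late starts make this error small compared to the height. In return, the pool cannot absorb a job at low positions. A job is therefore pooled only when its tower already has enough volume there.

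\begin{thm}\label{thm:main}
This algorithm is $O(\kappa\log\kappa)$-competitive. More precisely, $\E[\ALG(t)]\le O(\kappa\log\kappa)\cdot\OPT(t)$ at every time $t$.
\end{thm}

Appendix~\ref{app} contains the proof.

\appendix

\section{Randomized Algorithm for General Weights -- Proof of Theorem~\ref{thm:main}}\label{app}

The curves of the towers and of the pool do not depend on any random choice. Neither, then, do the assignment of jobs to lanes and the division of time between lanes. So the independence assumption of Theorem~\ref{thm:tower} holds for every tower.

\subsection{Charging Height to Optimum}

\begin{lem}\label{lem:height}
At time $t$, every lane has height at most $4\OPT(t)$.
\end{lem}

\begin{proof}
Call an assignment of points to pooled jobs \emph{valid} if every job gets at most its extent, and gets no point below its start. We claim that for every $x$, the sweep maximizes the integral of the slope over $[0,x]$ among valid assignments.

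Fix $\sigma>0$, and let $G$ be the set of jobs of slope at least $\sigma$. Let $x_0\le x$ be the least point such that the sweep assigns all of $(x_0,x)$ to $G$. The sweep uses a job of $G$ whenever one is available. Hence every job of $G$ that starts below $x_0$ has received its full extent below $x_0$. The other jobs of $G$ can get at most $x-x_0$ of $[0,x]$ in any valid assignment. So the sweep gives $G$ as much of $[0,x]$ as possible. Integrating over $\sigma$ proves the claim.

It follows that pooling a job $j$ of phase $c$ does not decrease $Q$. For $x\ge\Lambda_cw_j$, we may keep the old layout on $[0,x]$ and place all of $j$ in $[x,x+w_j]$. Thus $Q'(x+w_j)\ge Q(x)+p_j$ for such $x$. For $x\le\Lambda_cw_j$, the test in Step 1(a) gives $T(x+4w_j)\ge T(x)+p_j$. So the sum of the curves absorbs a pooled job with length $4w_j$. By \eqref{eq:T}, the same is true of a job sent to a tower. Now apply Lemma~\ref{lem:track}.
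\end{proof}

\subsection{Charging Weight to Height}

\begin{lem}\label{lem:pool}
If the pool has height $H$ and its jobs belong to $q$ phases, then their total weight is at most $2(q+1)H$.
\end{lem}

\begin{proof}
A job that has not been processed occupies more than $w_j/2$ of $[0,H]$. These jobs therefore weigh at most $2H$ in total.

Jobs of the same phase, weight and size class have the same start and slope. The sweep lays them out from last released to first released, so only the earliest alive one can be run. Thus at most one of them is partially processed. Jobs of phase $c$ are pooled only while $(\mathrm P_c)$ holds, so this phase has at most $\Lambda_c$ partially processed jobs of each weight $w$. If it has any, then $\Lambda_cw\le H$. Summing over the powers of two $w$ gives at most $2H$ per phase.
\end{proof}

\begin{lem}\label{lem:count}
Suppose that $(\mathrm P_c)$ held at the release of every job of phase $c$. Then, at any time $t$, a $c$-tower has at most $2c\Lambda_c^2$ alive jobs of each weight $w$.
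\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_c\ge2^{12}$. If the height of the tower at time $t$ is at most $(\Lambda+4)w$, let $t_0=t$. Otherwise, let $t_0$ be the moment just before the last release that raised the height above $(\Lambda+4)w$. We count the jobs alive at $t_0$ and the jobs received later.

At $t_0$ the height is at most $2\Lambda w$. By Lemma~\ref{lem:level}(c), levels heavier than $2c\Lambda w$ do not increase the height on the way down. The number $m$ of levels in $(w,2c\Lambda w]$ satisfies $(4c)^m\le2c\Lambda$, and so $2^m\le\sqrt{2\Lambda}\le\Lambda/2$. Lemma~\ref{lem:level}(b) now gives $H_w\le(3/2)^m\cdot2\Lambda w\le\Lambda^2w$, and then $N_w\le c\Lambda^2$.

After $t_0$ the height stays above $(\Lambda+4)w$, so truncation does not affect $T$ on $[0,(\Lambda+4)w]$. Let $T_0$ be the curve at $t_0$. By \eqref{eq:T}, at every moment from $t_0$ to $t$ we have on this interval
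\[
T(x)=\max_{F}\Bigl\{T_0\Bigl(x-2\sum_{j\in F}w_j\Bigr)+\sum_{j\in F}p_j\Bigr\}.
\]
Here $F$ ranges over the sets of jobs received since $t_0$ with $2\sum_{j\in F}w_j\le x$.

Suppose that the tower has received $\Lambda/2+2$ jobs of weight $w$ and size class $s$ since $t_0$. For $x\le\Lambda w$, a maximizing set $F$ contains at most $\Lambda/2$ of them. Adding two of the others to $F$ shows that $T(x+4w)\ge T(x)+2^s$. Hence every further job of this phase, weight and size class passes the test in Step 1(a), and is pooled. As there are at most $\Lambda$ size classes, the tower has received at most $\Lambda(\Lambda/2+2)\le\Lambda^2$ jobs of weight $w$ since $t_0$. The total is at most $(c+1)\Lambda^2$.
\end{proof}

\begin{lem}\label{lem:towerweight}
A $c$-tower of height $H$ has expected alive weight at most $(2ec+2)H$.
\end{lem}

\begin{proof}
Consider the last job of phase $c$. If $(\mathrm W_c)$ held at its release, then at most $K_c$ levels ever have an own job, and we apply Theorem~\ref{thm:tower} with $\theta=0$.

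Otherwise, $(\mathrm P_c)$ held at its release, and thus at all earlier releases. Let $M=2c\Lambda_c^2$ and $\theta=H/M$. By Lemma~\ref{lem:count}, the alive jobs of weight at most $\theta$ weigh at most $2M\theta=2H$ in total. The number of levels in $(\theta,cH]$ is at most
\[
1+\log_{4c}(2c^2\Lambda_c^2)\le3+\log\Lambda_c=K_c.
\]
So Theorem~\ref{thm:tower} bounds the expected weight of the remaining jobs by $2ecH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be the largest phase of any job. There are fewer than $\log C$ phases, and phase $c$ has $\log(4c)$ towers. By Lemmas~\ref{lem:height}, \ref{lem:pool} and~\ref{lem:towerweight},
\[
\E[\ALG(t)]\le4\OPT(t)\cdot\Bigl(2\log C+\sum_{c=4,8,\dots,C}(2ec+2)\log(4c)\Bigr)=O(C\log C)\cdot\OPT(t).
\]

It remains to show that $C=O(\kappa)$. The instance has at most $\log W+2$ distinct weights. Jobs of the same rounded weight have original weights within a factor of $2$, and so their sizes are within a factor of $\min\{P,2D\}$. They thus have at most $\log\min\{P,2D\}+2$ size classes. If $C>4$, then both $(\mathrm W_{C/2})$ and $(\mathrm P_{C/2})$ fail for the whole instance. Hence
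\[
2^{C/2}-1<\log W+2\qquad\text{and}\qquad 2^{\,2^{C/2}-4}<\log\min\{P,2D\}+2.
\]
The first inequality gives $C=O(\log\log W)$, and the second gives $C=O(\log\log\log\min\{P,D\})$.
\end{proof}

\end{document}
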